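\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pcorr}{\mathbb{P}^{\mathrm{corr}}}
\newcommand{\Pind}{\mathbb{P}^{\mathrm{ind}}}
\newcommand{\Ecorr}{\mathbb{E}^{\mathrm{corr}}}
\newcommand{\Eind}{\mathbb{E}^{\mathrm{ind}}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sL}{\mathsf{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Tree correlation testing determines the low-degree threshold\\ of sparse graph alignment}
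\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two sparse correlated Erd\H{o}s--R\'enyi graphs can be partially aligned in polynomial time whenever a one-sided test detects the correlation of their limiting Galton--Watson trees. Ganassali, Massouli\'e and Lelarge conjectured the converse. We prove their conjecture for low-degree polynomial estimators under $\ell^r$ loss, at every constant average degree, off the critical surface. If tree testing is feasible, polynomials of polylogarithmic degree achieve partial alignment for every $r$. If it is strictly infeasible, polynomials of degree $n^{c}$ do asymptotically no better than the zero estimator, for every $r$ above an explicit constant. Below Otter's threshold, every $r>2$ is covered.

The proof rests on an exact criterion for the tree problem. With density $\lambda$, correlation parameters $s,s'$ and tree likelihood ratios $L_d$, testing is infeasible if and only if $ss'\lambda^{2-q}\sup_d\E[L_d^q]\le1$ for some $q\in[1,2]$. The least such $q$, written $2-\delta$, also measures the cost of alignment. Our lower bound holds up to degree $n^{\min(\delta,1/2)-o(1)}$, and a non-local algorithm achieves error-free partial alignment in time $\exp(n^{\delta+o(1)})$ whenever $\lambda ss'>1$.
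\end{abstract}

\tableofcontents

\section{Introduction}

Sample a graph from $\mathrm{ER}(n,\lambda/n)$. Keep each edge with probability $s$ to form $G$, and independently with probability $s'$ to form $G'$. Then shuffle the nodes of $G'$ by a hidden permutation $\sigma_*$. For constant $\lambda,s,s'$ there are three natural questions about recovering a positive fraction of $\sigma_*$.
\begin{itemize}
\item Is it possible at all? This is the \textbf{information-theoretic question}. For $s=s'$ the threshold is known to be $\lambda ss'=1$ \cite{GLM,DD}.
\item Is it possible by comparing neighborhoods? This is \textbf{tree correlation testing}. When it is feasible, the algorithm MPAlign succeeds in polynomial time \cite{GML,MM}.
\item Is it possible with any efficient algorithm? This is the \textbf{computational question}.
\end{itemize}
Ganassali, Massouli\'e and Lelarge \cite[Conjecture 1]{GML} conjectured that the last two questions have the same answer. Maier and Massouli\'e \cite{MM} show that tree testing fails when $ss'$ is at most Otter's constant $\alpha\approx0.338$, and ask whether a non-local algorithm could work there.

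An unconditional proof of the conjecture is beyond current complexity theory. We prove it for estimators given by low-degree polynomials in the entries of both adjacency matrices. These estimators may depend on the whole of both graphs, including long cycles and global statistics. Let $L_d$ be the likelihood ratio of the tree problem at depth $d$, and put
\begin{equation}\label{eq:m}
m(q):=ss'\lambda^{2-q}\sup_d\Eind[L_d^q],\qquad q\ge1 .
\end{equation}

\begin{theorem}[main results, informal statement]
Let $s,s'\in(0,1)$ and $\lambda ss'>1$.
\begin{enumerate}[label=(\roman*)]
\item Off the critical surface, low-degree polynomials achieve partial alignment in every $\ell^r$ loss if and only if tree correlation testing is feasible (Theorem \ref{thm:main}).
\item Tree testing is infeasible if and only if $m(q)\le1$ for some $q\in[1,2]$ (Theorem \ref{thm:criterion}). Write $2-\delta$ for the least such $q$.
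\item Inside the infeasible region, polynomials need degree at least $n^{\min(\delta,1/2)-o(1)}$, and partial alignment is possible in time $\exp(n^{\delta+o(1)})$ (Theorems \ref{thm:main} and \ref{thm:algo}).
\end{enumerate}
\end{theorem}

The two ends of the interval in (ii) are the two known obstructions: $m(1)\le1$ means $\lambda ss'\le1$, and $m(2)\le1$ means $ss'\le\alpha$. Under the usual heuristic that degree $D$ corresponds to time $\exp(\widetilde O(D))$, the bounds in (iii) match when $\delta\le1/2$. This is the case whenever $\lambda(ss')^2\ge1$.

The lower bound needs a loss exponent $r>2$. One can take $r=3$ when $\delta\le1/2$, and any $r>2$ when $ss'<\alpha$. We do not prove it for the squared loss, which is the usual choice in the low-degree literature.

\subsection{Related work}

\paragraph{Trees and algorithms.} The link between tree testing and alignment is developed in \cite{GML,PSSZ}. Testing is infeasible for $ss'\le\alpha$, and feasible for $ss'>\alpha$ once $\lambda$ is large \cite{GMS,MM}. Other polynomial-time algorithms above Otter's threshold appear in \cite{MWXY,CWY}. For degrees at least logarithmic, Mossel and Xu \cite{MX} obtain subexponential algorithms by enumerating seeds and finding disjoint paths to them. Our algorithm combines their idea with the $k$-core certificates of \cite{CKMP}, and scores paths by tree likelihood ratios.

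\paragraph{Hardness.} Ding, Du and Li \cite{DDL} prove that polynomials of certain subpolynomial degrees cannot \emph{detect} graph correlation below Otter's threshold; see also \cite{CDGL}. Li \cite{Li} deduces hardness of partial alignment there, assuming the low-degree conjecture. Above Otter's threshold, detection is easy at every constant degree \cite{MWXY2}. Arguments through detection therefore cannot follow the tree threshold, which is expected to lie above Otter's for small $\lambda$ \cite{PSSZ,GMS}.

\paragraph{Low-degree estimation.} The framework is due to Schramm and Wein \cite{SW}, and sharp thresholds for several models are in \cite{SoW}. Montanari and Wein \cite{MW} show that message passing is optimal among constant-degree polynomials in rank-one matrix estimation. Low-degree bounds are evidence of hardness only, and the general conjecture has counterexamples \cite{BHJK}.

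\subsection{Main contributions}
\begin{enumerate}[label=(\alph*)]
\item Theorem \ref{thm:criterion} turns infeasibility of tree testing into a quantitative bound. Its proof uses an idea from the theory of extremal particles in branching random walks \cite{Big}.
\item Theorem \ref{thm:main} is proved directly for estimation. We compare true pairs of nodes with planted copies of correlated trees, at many places simultaneously, and derive a closed system of inequalities for the differences. The linear part contracts because $m(q)<1$, in the spirit of robust reconstruction \cite{JM}. The degree bound makes the system finite.
\item Theorem \ref{thm:algo} gives a subexponential algorithm at constant degree all the way down to $\lambda ss'=1$. Its exponent is the one that appears in the lower bound.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:model} defines the models, and Section \ref{sec:trees} proves the tree criterion. Section \ref{sec:poly} states and proves the main theorem. Section \ref{sec:algo} presents the algorithm, and Section \ref{sec:end} concludes. Appendix \ref{app} contains four deferred proofs.

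\subsection{Notations}
Throughout, $s,s'\in(0,1)$ and $\mu:=\lambda ss'$. Objects attached to $G$ are called \emph{left}, and those attached to $G'$ \emph{right}. The law of the Galton--Watson tree with $\Poi(\theta)$ offspring is $\GW^{(\theta)}$. Constants $C$ do not depend on $n$ and may change from line to line. Norms of functions of two trees are taken under the independent law.

\section{Setting and random graph model}\label{sec:model}

\subsection{Correlated graphs and trees}
Each pair of nodes in $[n]$ is independently a \emph{common} edge with probability $\mu/n$, a \emph{left-only} edge with probability $(\lambda s-\mu)/n$, a \emph{right-only} edge with probability $(\lambda s'-\mu)/n$, and a non-edge otherwise. This defines $G$ and, after relabeling by a uniform permutation $\sigma_*$, the graph $G'$. It is the model of \cite{MM} with equal node numbers. When analyzing a procedure that commutes with relabeling, we take $\sigma_*=\mathrm{id}$.

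Let $\Pind=\GW^{(\lambda s)}\otimes\GW^{(\lambda s')}$. Under $\Pcorr$, the roots of $(t,t')$ have $\Poi(\mu)$ common children, which carry independent samples of $\Pcorr$. The left root has $\Poi(\lambda s-\mu)$ further children carrying independent $\GW^{(\lambda s)}$ trees, and symmetrically on the right. Let $L_d$ be the likelihood ratio of $\Pcorr$ to $\Pind$ for the unlabeled trees cut at depth $d$. It is a positive $\Pind$-martingale.

\begin{definition}
Tree testing is \emph{feasible} if there are tests at depth $d$ whose type I error tends to $0$ and whose power stays bounded away from $0$. It is \emph{strictly infeasible} if it is infeasible at the parameters $(\lambda/u,us,us')$ for some $u>1$.
\end{definition}

Changing $u$ changes the correlation and preserves both marginal laws. Feasibility is monotone in $u$, by the channel used in Lemma \ref{lem:thin} below. So each such curve contains at most one point that is neither feasible nor strictly infeasible. These points form the \emph{critical surface}.

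We use three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item Testing is infeasible if and only if $(L_d)$ is uniformly integrable. If it is feasible, then $\mu>1$ and $\liminf_d\mu^{-d}\log L_d>0$ with positive $\Pcorr$-probability \cite[Theorem 4.9]{MM}.
\item If $v,v'$ are children of the two roots, with subtrees $t_v,t'_{v'}$, then
\[
L_{d+1}(t,t')\ge\lambda^{-1}L_d(t_v,t'_{v'})\,L_{d+1}(t\setminus t_v,\,t'\setminus t'_{v'}).
\]
The right side is the sum of the terms that match $v$ to $v'$ in the recursive formula of \cite[Proposition 4.3]{MM}.
\item One has $m(2)=\Phi(ss')$, where $\Phi$ is the generating function of unlabeled rooted trees by number of nodes \cite[Corollary 4.8]{MM}. Moreover $\Phi(\alpha)=1$, and $\Phi=\infty$ beyond $\alpha$ \cite{Otter}.
\end{enumerate}

\subsection{Polynomial estimators}
An \emph{estimator of degree $D$} is an $n\times n$ matrix $F$ of real polynomials of degree at most $D$ in the edge indicators of $G$ and $G'$. Set
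\[
\mathrm{ov}(F):=\frac1n\E\sum_iF_{i\sigma_*(i)},\qquad
\|F\|_r^r:=\frac1{n^2}\E\sum_{i,j}|F_{ij}|^r,\qquad
\mathrm{loss}_r(F):=\frac1n\E\sum_{i,j}\big|F_{ij}-\one_{\sigma_*(i)=j}\big|^r .
\]
The zero estimator has loss $1$. For a matrix with entries in $\{0,1\}$, the loss counts missed and wrong matches, and does not depend on $r$.

\section{A criterion for tree correlation testing}\label{sec:trees}

\begin{theorem}\label{thm:criterion}
Tree testing is infeasible if and only if $m(q)\le1$ for some $q\in[1,2]$.
\end{theorem}

\begin{proof}
If $m(1)=\mu\le1$, or if $m(q)<\infty$ for some $q>1$, testing is infeasible by (F1).

Conversely, suppose that testing is infeasible and that $m>1$ on $[1,2]$. Then $L:=\lim L_d$ is the density of $\Pcorr$ with respect to $\Pind$. By (F3), $\Eind[L^2]=\infty$. Hence $L$ is unbounded, and
\[
\mu\,\Ecorr[(L/\lambda)^p]=m(1+p)>1\qquad\text{for all }p\ge0 .
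\]
Let $E_A$ be the event that $|\log(L/\lambda)|\le A$ and that the pair of subtrees at every common child of the root has $\log L\le A$. Put $\nu(\cdot):=\mu\,\Pcorr(\log(L/\lambda)\in\cdot\,,\,E_A)$. For large $A$, the measure $\nu$ charges $(1,\infty)$. Monotone convergence and compactness then give an $A$ with
\begin{equation}\label{eq:nu}
\inf_{p\ge0}\int e^{p\xi}\,\nu(d\xi)>1 .
\end{equation}

Let $T(z):=\Pcorr(\log L>z)$ and $z\ge2A$. For a common child $v$, let $L_v$ be the likelihood ratio of its subtrees, and $L^{v}$ that of the pair left after removing them. Call $v$ a witness if this remaining pair satisfies $E_A$ and $\log L_v+\log(L^v/\lambda)>z$. A witness has $\log L_v>A$, so there is at most one. By (F2), its existence implies $\log L>z$. The Mecke formula for Poisson processes now gives
\[
T(z)\ge\int T(z-\xi)\,\nu(d\xi)\ge\int T\big(\max(z-\xi,2A)\big)\,\nu(d\xi).
\]
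Iterate this $\ell$ times from $z=2A$. The argument of $T$ ends at $2A$ if all suffix sums of $(\xi_1,\dots,\xi_\ell)$ are nonnegative. Every sequence with nonnegative sum has a cyclic shift with this property. Therefore
\[
T(2A)\ge T(2A)\,\ell^{-1}\nu^{*\ell}([0,\infty)).
\]
By \eqref{eq:nu} and Cram\'er's theorem, $\nu^{*\ell}([0,\infty))$ grows exponentially. So $T(2A)=0$, which contradicts the unboundedness of $L$.
\end{proof}

\begin{definition}
If $\mu>1$ and tree testing is infeasible, set
\[
q_*:=\min\{q\in[1,2]:m(q)\le1\}>1,\qquad\delta:=2-q_*.
\]
\end{definition}

The function $m$ is log-convex and satisfies $m(q)\ge ss'\lambda^{2-q}$. It follows that
\begin{equation}\label{eq:deltabounds}
\delta\le\frac{\log(1/ss')}{\log\lambda}<1,\qquad\text{and}\qquad
\delta\ge\frac{\log(1/\Phi(ss'))}{\log(\mu/\Phi(ss'))}\quad\text{if }ss'<\alpha .
\end{equation}

The lower bound will set aside a few edges that are not common. For small $\gamma\ge0$, the \emph{thinned model} has mean degrees $\lambda s-\gamma$ and $\lambda s'-\gamma$, and the same $\mu$. We write $\tilde\lambda$, $\tilde L_d$ and $\tilde m$ for its quantities, so that $\tilde\lambda\mu=(\lambda s-\gamma)(\lambda s'-\gamma)$.

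\begin{lemma}\label{lem:thin}
Let $\mu>1$ and let tree testing be strictly infeasible. There is $q_+\in(q_*,2]$, equal to $2$ if $ss'<\alpha$, with the following property. For each $q\in(q_*,q_+)$ and all small $\gamma>0$, the martingale $\tilde L_d$ converges in $L^{q_+}$ to a limit $\tilde L$, and $\tilde m(q)<1$. In particular $\delta>0$.
\end{lemma}

\begin{proof}
Use a superscript $+$ for an infeasible model $(\lambda/u,us,us')$ with $u>1$. Choose $q_+\in(1,2]$ with $m^+(q_+)\le1$. If $ss'<\alpha$, take $u$ close to $1$ and $q_+=2$.

Apply the following channel to each tree separately. Keep each edge with probability $u^{-1/2}$, and take the component of the root. Then attach independent Galton--Watson trees at every node, so as to reach the mean degree of the thinned model. For all small $\gamma\ge0$, this maps the two hypotheses of the $+$ model to those of the thinned model. Thus $\tilde L_d$ is a conditional expectation of $L_d^+$, and
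\begin{equation}\label{eq:dp}
\|\tilde L_d\|_{q_+}\le\|L^+\|_{q_+},\qquad\|\tilde L-\tilde L_d\|_{q_+}\le\|L^+-L_d^+\|_{q_+}.
\end{equation}
At $\gamma=0$ we get $m(q_+)\le u^{-q_+}m^+(q_+)<1$. So $q_*<q_+$, and $m<1$ on $(q_*,q_+)$ by log-convexity.

For fixed $d$ and $q<q_+$, uniform integrability gives $\|\tilde L_d\|_q\to\|L_d\|_q$ as $\gamma\to0$. The second bound in \eqref{eq:dp} is uniform in $\gamma$, so $\tilde m(q)\to m(q)<1$.
\end{proof}

\section{From trees to polynomials and back}\label{sec:poly}

\begin{theorem}\label{thm:main}
Let $\mu>1$.
\begin{enumerate}[label=(\roman*)]
\item If tree testing is feasible, there are $\beta>0$ and estimators $F$ of degree $(\log n)^{O(1)}$ such that $\mathrm{loss}_r(F)\le1-\beta+o(1)$ for every fixed $r\ge1$.
\item Suppose that tree testing is strictly infeasible. Let $0<x<\min(\delta,1/2)$ and $r\ge(2-\delta)/(1-\delta)$. There is a constant $C$ such that, for large $n$, every estimator of degree at most $n^x$ satisfies
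\begin{equation}\label{eq:main}
\mathrm{ov}(F)\le C\|F\|_r\qquad\text{and}\qquad\mathrm{loss}_r(F)\ge1-Cn^{-1/r}.
\end{equation}
If $ss'<\alpha$, the same holds for every $r>2$, provided that also $x<(r-2)/(r-1)$.
\end{enumerate}
\end{theorem}

The first inequality in \eqref{eq:main} says that the mean score of a true pair is at most a constant times the $L^r$ size of the score of a uniformly random pair. It implies the second. Indeed, if the loss is at most $1$, then $\|F\|_r\le2n^{-1/r}$, and Jensen's inequality on the true pairs gives $\mathrm{loss}_r(F)\ge|1-\mathrm{ov}(F)|^r$.

\subsection{The feasible side}

\begin{proof}[Proof of (i) in Theorem \ref{thm:main}]
By (F1) there is $c>0$ such that the tests $\{\log L_d\ge c\mu^d\}$ have power bounded below. Their type I error is at most $\exp(-c\mu^d)$. Take $d=\Theta(\log\log n)$ so that this is at most $n^{-5}$, and let $k$ be a large power of $\log n$.

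We use the dangling tree rule of \cite{GML,MM}. Set $\hat X_{ij}=1$ if the following hold, and $\hat X_{ij}=0$ otherwise. The edges of $G$ that meet the ball of radius $d$ around $i$ form a tree with at most $k$ nodes. The same is true for $j$ in $G'$. Three disjoint pairs of children of $i$ and $j$ have subtrees that pass the test.

For a true pair, the two neighborhoods agree with a sample of $\Pcorr$ with probability $1-o(1)$. So $\hat X_{ii}=1$ with probability at least some $\beta>0$.

Now let $i\ne j$. In expectation, only $(\log n)^{O(1)}$ pairs are such that the ball of radius $3d+3$ around $i$ in $G\cup G'$ contains both $j$ and a cycle. For every other pair, at most one path joins $i$ to $j$ inside that ball. This path uses at most one child of $i$ and one of $j$, so one of any three disjoint pairs of children has node-disjoint subtrees. For given $i,j$ and children, two prescribed disjoint trees with at most $k$ nodes appear with probability at most $1+o(1)$ times their probability in independent graphs. These pairs therefore contribute $O(n^4n^{-5})$ wrong matches in expectation. Hence $\mathrm{loss}_r(\hat X)\le1-\beta+o(1)$.

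Finally, $\hat X_{ij}$ is a sum over at most $n^{4k}$ pairs of labeled trees. Each term is a product of edge indicators times $\one_{M=0}$, where $M$ counts the other edges at nodes of depth at most $d$. Replace $\one_{M=0}$ by $\sum_{l<J}(-1)^l\binom Ml$, with $J=\lceil k\log^2n\rceil$. The error is at most $2^M\one_{M\ge J}$, whose $L^r$ norm is at most $e^{C_rk-J}$. The resulting polynomial has degree at most $2k+J$, and is within $n^{-\omega(1)}$ of $\hat X_{ij}$ in every $L^r$.
\end{proof}

\subsection{Rooted polynomials and patterns}

The rest of this section proves (ii). Since $\|F\|_r$ increases with $r$, we may assume that $r=q/(q-1)>2$, where $q\in(q_*,q_+)$ and $x<\min(1/2,2-q)$. Fix $\gamma<\lambda\min(s,s')-\mu$ as in Lemma \ref{lem:thin}. Put $D:=\lfloor n^x\rfloor+2$ and $K:=\lceil D\log^3n\rceil$. Then
\begin{equation}\label{eq:small}
K^2/n\to0,\qquad Kn^{q-2}\to0,\qquad K^{1+1/r}n^{-1/q}\to0 .
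\end{equation}
For the last limit, note that $(r-1)/(r+1)$ lies between $1/2$ and $2-q=(r-2)/(r-1)$, so it exceeds $x$.

We need polynomials that have several roots and can be evaluated on graphs of any size.

\begin{definition}
A \emph{frame} is a pair of finite multigraphs, both containing a set $Z\subseteq[n]$ of \emph{seeds}, together with $k$ \emph{ports}. A port is a pair of \emph{marks}, one on a left node and one on a right node.

A \emph{template} is a pair of simple graphs whose nodes may carry labels that name marks or seeds. A node may have several labels, and every isolated node has at least one. The number of edges plus the number of mark labels is at most $D$.

The value of a template on a frame is the sum, over all pairs of injections that respect the labels, of the product of the multiplicities of the image edges. Let $\cF(k,Z)$ be the linear span of these functions.
\end{definition}

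A function $H\in\cF(k,Z)$ is affine in each edge multiplicity. It is invariant under separate relabelings of the two graphs that fix $Z$, and under adding isolated nodes.

Averaging an estimator over all relabelings preserves its overlap and does not increase its norm. After this averaging, $(i,j)\mapsto F_{ij}$ is the restriction of an element of $\cF(1,\emptyset)$.

For $N\ge n$, let $\|H\|_{(N)}$ be the $L^r$ norm of $H$ on the following random frame. The graphs are sampled on $[N]$ with the edge probabilities of Section \ref{sec:model} and the identity alignment, and all marks are independent and uniform. Write $\|H\|:=\|H\|_{(n)}$. For $k\le3D$ and $|Z|\le3K$, we have on every frame with $e$ edges
\begin{equation}\label{eq:trivial}
|H|\le n^{CD}(1+e)^D\|H\| .
\end{equation}
To see this, fix the marks, which costs a factor $n^{2k}$, and expand $H$ in a product orthonormal basis. Each state of a pair has probability at least $1/(Cn)$, so $|H|\le n^{CD}\|H\|$ on all simple graphs on $[n]$. Inclusion--exclusion gives such a bound for the coefficient of each monomial, and invariance transfers it to any node set.

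\begin{lemma}[small influence]\label{lem:influence}
Let $H\in\cF(k,Z)$ with $k\le3D$ and $|Z|\le3K$, and let $n\le N\le2n$. For a set $S\subseteq[N]\setminus Z$ of bounded size, let $H^{-S}$ be the value of $H$ after deleting all edges at $S$. Uniformly in $H$ and $N$,
\[
\|H-H^{-S}\|_{(N)}=o(\|H\|_{(N)}),\qquad\|H\|_{(N+1)}\le(1+o(1))\|H\|_{(N)} .
\]
\end{lemma}

\begin{definition}
A \emph{pattern} $\pi$ is a pair of finite multigraphs on new nodes. It may \emph{occupy} some ports, by placing their marks on new nodes. New nodes may carry \emph{legs}, which are edges whose other end is still to be chosen. Some left legs are paired with right legs to form \emph{double legs}, and the other legs are \emph{single}.

The size $|\pi|$ is the total number of nodes, edges, legs and marks. With degrees that include legs, set
\[
\kappa(\pi):=\prod_v(\deg v)!^{1/r},\qquad
\chi(\pi):=\#\text{edges}+\#\text{marks}+\#\text{unmarked components}-\#\text{nodes},
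\]
where legs do not count as edges.
\end{definition}

A forest with at most one mark per component has $\chi=0$. Adding an edge raises $\chi$ by $0$ or $1$.

Let $H\circ\pi$ be the function obtained by adding $\pi$ to the frame before evaluating $H$. Each double leg becomes a new port, and ends at the two marks of that port. We fix the ends of the single legs in $[n]$ and declare them to be seeds. Then $H\circ\pi$ again belongs to a space $\cF(k',Z')$ with the same $D$, because a template edge that is mapped to a leg is replaced by one label. In the norm $\|H\circ\pi\|$, the ends of the single legs are also taken independent and uniform.

\begin{lemma}[cost of a pattern]\label{lem:cost}
Let $H\in\cF(k,Z)$ with $k\le3D$ and $|Z|\le3K$, and consider patterns of size at most $K$.
\begin{enumerate}[label=(\alph*)]
\item One has $\|H\circ\pi\|\le C^{|\pi|}\kappa(\pi)n^{\chi(\pi)/r}\|H\|$.
\item Let $\pi_J$ be $\pi$ with a further set $J$ of ports placed on one given pair of its nodes. Then
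\[
\Big(\sum_{|J|=i}\|H\circ\pi_J\|^r\Big)^{1/r}\le C^{|\pi|+i}\kappa(\pi)n^{(\chi(\pi)+2i)/r}\|H\| .
\]
\item Let $\pi$ have bounded size and $\chi(\pi)=0$, and let $\pi^-$ be $\pi$ without one of its unmarked components. Then $\|H\circ\pi-H\circ\pi^-\|=o(\|H\|)$. Here the ends of deleted legs are kept as unused variables.
\end{enumerate}
\end{lemma}

Both lemmata are proved in Appendix \ref{app}.

\subsection{Comparing true pairs with planted trees}

A \emph{state} is a rule, possibly with signed weights, for filling one port of the random frame on $[n]$. The \emph{true state} $\Theta$ places the port at $(u,u)$, with $u$ uniform in $[n]$.

Other states are signed measures $\nu$ on patterns that have $\chi=0$ and occupy one port. The single legs of such a pattern end at independent uniform nodes of $[n]$, and its double legs are in the state $\Theta$. We also allow linear combinations of states, and substitution of a state at a double leg. Legs always end in $[n]$, so states at different ports are chosen independently. Write $\langle\nu_1,\dots,\nu_k\rangle H$ for the resulting expectation of $H$.

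Call $\nu$ \emph{tame} if $\sum_\pi|\nu(\pi)|\kappa(\pi)A^{|\pi|}<\infty$ for every $A$. Tameness is preserved by substitution. We use the following states.
\begin{itemize}
\item $\cR(\nu)$ places the port on a new pair of nodes. This pair has $\Poi(\mu)$ double legs in the state $\nu$, $\Poi(\lambda s-\mu)$ left single legs and $\Poi(\lambda s'-\mu)$ right single legs.
\item $\cQ_h$ places the port on the roots of two independent trees of the thinned model, cut at depth $h$. Nodes of depth less than $h$ are new nodes, and edges leading to depth $h$ are single legs. These edges and legs are called \emph{ordinary}. Every new node also receives $\Poi(\gamma)$ \emph{spare} single legs.
\item For a function $w$ of the two ordinary trees, $w\cQ_h$ is $\cQ_h$ weighted by $w$.
\end{itemize}
For a depth $d$ to be chosen, set
\[
\cA:=\tilde L_d\cQ_d,\qquad\cA':=\tilde L_{d+1}\cQ_{d+1},\qquad\Delta:=\Theta-\cA .
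\]
The state $\cR(\Theta)$ is tame because $r>2$. So are $\cA$ and $\cA'$, since they arise from such Poisson rules by finitely many substitutions.

Both $\Theta$ and $\cA$ have total mass $1$. With $\Delta^k$ standing for $k$ copies of $\Delta$, this gives
\begin{equation}\label{eq:vanish}
\langle\Delta^k\rangle H=0\qquad\text{if }k>2D .
\end{equation}
Indeed, give the potential new nodes at each port fixed names. For a given template and a given injection, the corresponding term depends on the choices made at no more than $2D$ ports. Integrating over any other port gives zero.

For $\eps\in(0,1)$ to be chosen, define
\begin{equation}\label{eq:M}
\cM:=\sup\frac{|\langle\Delta^k\rangle H|}{\eps^k\,e^{|Z|/\log n}\,\|H\|},
\end{equation}
where the supremum is over $k\le2D$, $|Z|\le3K$ and nonzero $H\in\cF(k,Z)$. By \eqref{eq:trivial} and tameness, the numerator is at most $n^{CD}\|H\|$. So $\cM$ is finite. For large $n$, \emph{the ratio is at most $1$ if $k=0$ or $|Z|>K$}. Our goal is to show that $\cM=1$.

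We first record how $\cM$ controls patterns. Let $|Z|\le2K$ and $|\pi|\le K$, and suppose that $H\circ\pi$ has $l$ ports. Averaging over the ends of the single legs, we get
\begin{equation}\label{eq:value}
\big|\E\langle\Delta^l\rangle(H\circ\pi)\big|\le\cM\,\eps^l\,e^{(|Z|+|\pi|)/\log n}\,\|H\circ\pi\| .
\end{equation}
In a product of $O(D)$ tame states, the patterns of total size above $K$ contribute at most $n^{CD}e^{-K}\|H\|$, by \eqref{eq:trivial}. This is $o(\eps^{2D}\|H\|)$, and we discard such patterns from now on.

For $H\in\cF(l+1,Z)$, write
\[
[\nu]_H:=\langle\nu,\Delta^l\rangle H,\qquad U_H:=\cM\,\eps^l\,e^{|Z|/\log n}\,\|H\| .
\]
Expand each $\Theta$ as $\cA+\Delta$, and apply \eqref{eq:value} and Lemma \ref{lem:cost}(a). For every tame $\nu$ this gives
\begin{equation}\label{eq:crude}
|[\nu]_H|\le U_H\sum_\pi|\nu(\pi)|\kappa(\pi)C^{|\pi|}+o(U_H),\qquad\text{and}\qquad|[\Theta]_H|\le CU_H .
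\end{equation}

Write $\nu\approx\nu'$ if $[\nu]_H-[\nu']_H=o(U_H)$ uniformly over $l\le2D$ and $|Z|\le K+R$, for each fixed $R$. By \eqref{eq:crude}, a tame state can be truncated to patterns of bounded size, at the cost of an arbitrarily small multiple of $U_H$. So the relation $\approx$ is preserved by substitution at the legs of a tame state: truncate, and then treat one leg at a time.

\begin{lemma}[rules of calculation]\label{lem:rules}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Deleting unmarked components from the patterns of a tame state gives an equivalent state. The surviving half of a double leg becomes a single leg.
\item One has $\Theta\approx\cR(\Theta)$.
\item Up to equivalence, a left single leg may be replaced by an edge to a new node with $\Poi(\lambda s)$ single legs, and similarly on the right.
\item If $H$ ignores one of the two marks of its first port, then $[\Delta]_H=o(U_H)$.
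\end{enumerate}
\end{lemma}

\begin{proof}
Rule (a) follows from Lemma \ref{lem:cost}(c). We apply the argument for \eqref{eq:crude} to the difference $H\circ\pi-H\circ\pi^-$.

For (b), let $H_z$ be $H$ with its first port fixed at $(z,z)$, where $z\in Z$, and set
\[
\tilde H:=\frac n{n-|Z|}\Big(H-\frac1n\sum_{z\in Z}H_z\Big).
\]
Since $\sum_z\|H_z\|^r\le n^2\|H\|^r$, H\"older's inequality gives
\[
\|\tilde H-H\|\le C(Kn^{q-2})^{1/q}\|H\|=o(\|H\|).
\]
Add a node $v=n+1$ to the random graphs. Let $\Delta_+$ be $\Delta$ with all uniform choices made in $[n+1]$, and put the last $l$ ports in this state. The nodes outside $Z$ are exchangeable, so the following two numbers are equal:
\begin{enumerate}[label=(\Roman*)]
\item the expectation of $H$ with its first port at $(v,v)$;
\item the expectation of $\tilde H$ with its first port in the state $\Theta$.
\end{enumerate}
Regard $v$ as a pair of new nodes. Our functions are affine in each multiplicity, so we may replace the edges at $v$ by the legs of $\cR(\Theta)$, with $\mu(1-\lambda/n)$ in place of $\mu$. This preserves the means of the left and right multiplicities of each pair, and the mean of their product.

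Suppose that $\Delta_+$ is replaced by $\Delta$. Then (I) becomes $[\cR(\Theta)]_H+o(U_H)$ by \eqref{eq:crude}, and (II) becomes $[\Theta]_H+o(U_H)$ by Lemma \ref{lem:cost}(c). It remains to justify the replacement. Write
\[
\Delta_+=\Delta+\frac1{n+1}\delta_{(v,v)}+\Gamma,\qquad\Gamma:=-\frac1{n+1}\Theta-(\cA_+-\cA),
\]
where $\delta_{(v,v)}$ places the port at $(v,v)$. Expand this at all $l$ ports. Consider the terms with $i$ ports at $(v,v)$ and $j$ ports in the state $\Gamma$.

The uniform law on $[n+1]$ equals $\mathsf u+(\delta_v-\mathsf u)/(n+1)$, where $\mathsf u$ is uniform on $[n]$. So each term of $\Gamma$ carries at least one factor $1/n$, and at least one such factor for every leg that ends at $v$. Each such leg raises $\chi$ by at most $1$ and multiplies $\kappa$ by at most $K^{1/r}$. In Lemma \ref{lem:cost}, a port in the state $\Gamma$ thus costs $C(Kn)^{1/r}/n$ in total.

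There are at most $(2D)^j$ choices for these ports. We sum over the at most $(2D)^i$ choices of the other $i$ ports by H\"older's inequality and Lemma \ref{lem:cost}(b). By \eqref{eq:value}, the terms under consideration add up to at most
\[
CU_H\big(CD^{1/q}n^{2/r-1}\big)^i\big(CDK^{1/r}n^{-1/q}\big)^j,
\]
where $C$ absorbs a factor $1/\eps$ per port. Since $2/r-1=(q-2)/q$, both brackets tend to $0$ by \eqref{eq:small}. Summing over $i+j\ge1$ proves (b).

For (c), view the end of the leg as a port in the state $\Theta$ whose right mark is ignored. Apply (b). The ignored mark can be moved to an isolated new node, after which (a) deletes the right node of $\cR(\Theta)$.

For (d), delete in the same way the tree of $\cA$ that carries the ignored mark. The other tree has the law obtained from a uniform mark by $d$ generations of the replacement in (c).
\end{proof}

By rule (c), $w\cQ_h\approx w\cQ_{h+1}$ when $w$ depends on the trees only up to depth $h$. The same rule and the recursive definition of the correlated law give
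\begin{equation}\label{eq:RA}
\cR(\cA)\approx\cA' .
\end{equation}

\subsection{A bound with the exact tree norm}

The bound \eqref{eq:crude} loses a constant for each node. The next lemma does not.

Let $W(v,v')$ be a weight that depends on the two ordinary trees and on a pair of their new nodes. Let $\nu_{W,j}$ be the following state. Sample $\cQ_h$, sum over $(v,v')$ with weight $W(v,v')$, and attach at $(v,v')$ a further $j$ double legs in the state $\Delta$.

\begin{lemma}\label{lem:sharp}
There is a constant $C_0$, depending only on $q$ and $\gamma$, such that for every fixed tame state $\nu_{W,j}$, uniformly over $l\le2D$ and $|Z|\le K$,
\begin{align}
|[\nu_{W,j}]_H|&\le\Big(C_0^{j+1}j!\,\eps^j\,\Big\|\sum_{v,v'}|W(v,v')|\Big\|_q+o(1)\Big)U_H,\label{eq:sharp1}\\
|[\nu_{W,1}]_H|&\le\Big(C_0\,\eps\,\Big(\E\sum_{v,v'}|W(v,v')|^q\Big)^{1/q}+o(1)\Big)U_H .\label{eq:sharp2}
\end{align}
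\end{lemma}

\begin{proof}
By \eqref{eq:crude}, it is enough to prove the bounds for the part of $\nu_{W,j}$ on patterns of size at most $R$, for each fixed $R$. The $j$ double legs count as $2j$ legs in this size.

\emph{Step 1: partners.} In the random graphs, every node has a partner in the other graph. We therefore give each left new node a new right partner. Copy each ordinary left edge or leg to the partners, independently with probability $\mu/(\lambda s-\gamma)$. A leg and its copy form a double leg in the state $\Theta$. Give each partner $\Poi(\lambda s'-\mu)$ single legs. Treat the right tree symmetrically.

Condition the total number of these last legs to be at most a constant, chosen so that the condition has probability at least $1/2$. All added components are unmarked, so the new state is equivalent to the old one.

\emph{Step 2: the planted frame is typical.} Plant a sample of $\cQ_h$ with its partners at the first port, and take the other marks uniform. Let $Y$ be the value of $H$ if the sample has size at most $R$, and $0$ otherwise. We claim that
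\begin{equation}\label{eq:Y}
\E|Y|^r\le3\|H\|^r .
\end{equation}
Consider the random frame on $[n+R]$. Declare left-only and right-only edges to be spare independently, so that each kind of spare edge has probability $\gamma/n$. Explore $G$ from the left mark of the first port along edges that are not spare, and $G'$ likewise from the right mark. Let $B$ be the set of nodes found at depth less than $h$.

The edges of both graphs at $B$ form a pattern with partners. Require that $B$ avoids the seeds and the other marks. Require also that $B$, its neighbors and all marks avoid the last $R-|B|$ nodes. Each fixed shape then appears with asymptotically its probability under $\cQ_h$ with unconditioned partners, and different shapes give disjoint events.

Now delete the last $R-|B|$ nodes. Given the shape, what remains is the planted frame on $[n]$, up to relabeling and to the requirement that the legs at a node and at its partner have distinct ends. By Lemma \ref{lem:influence}, the deletion and the change of size affect the norm by a factor at most $1+o(1)$. The conditioning in Step 1 costs a factor $2$.

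Coinciding ends have probability $O(1/n)$. When they occur, $H$ is a bounded linear combination of its values on shapes with distinct ends, because it is affine in multiplicities. Each of these shapes appears around the first port with probability bounded below. This event thus contributes $O(\|H\|^r/n)$, and \eqref{eq:Y} follows.

\emph{Step 3: averaging before taking the norm.} Let $\omega$ record the shape, and the ends of all legs except the $j$ double legs in the state $\Delta$. Making these ends seeds, we have
\[
[\nu_{W,j}]_H=\E_\omega\langle\Delta^{j+l}\rangle H_\omega+o(U_H).
\]
Here $H_\omega$ includes the weights $W$ and has a bounded number of extra seeds. Also $\E_\omega\|H_\omega\|^r=O(\|H\|^r)$ by \eqref{eq:Y}.

Put $\bar H:=\E_\omega H_\omega$. Let $\hat H$ be the average of $\lfloor\sqrt{\log n}\rfloor$ independent copies of $H_\omega$. It has $o(\log n)$ extra seeds. The Marcinkiewicz--Zygmund inequality gives $\E\|\hat H-\bar H\|=o(\|H\|)$. Applying \eqref{eq:M} to $\hat H$ and taking expectations, we obtain
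\begin{equation}\label{eq:Hbar}
|[\nu_{W,j}]_H|\le\big(\eps^j\|\bar H\|/\|H\|+o(1)\big)U_H .
\end{equation}

\emph{Step 4: duality.} Let $g$ be a function of the random frame with $j+l$ ports, with $\E|g|^q\le1$. The spare legs form Poisson processes that are independent of $W$ and of the partners. The Mecke formula gives
\[
\E[\bar Hg]=\E[Y\Xi],\qquad\Xi:=\gamma^{-2j}\sum_{v,v'}W(v,v')\sum g .
\]
The inner sum runs over $j$-tuples of distinct spare legs at $v$ and at $v'$, whose ends give the $j$ new ports of $g$.

Given the ordinary trees, the inner sum has $L^q$ norm at most $\E[(\xi)_j^2]\le C^jj!$, where $\xi\sim\Poi(\gamma)$ and $(\xi)_j$ is the falling factorial. H\"older's inequality, \eqref{eq:Y} and \eqref{eq:Hbar} now give \eqref{eq:sharp1}.

For \eqref{eq:sharp2}, let $(z,z')$ be the new port. Before Step 3, replace $H_\omega(z,z')$ by
\[
H_\omega(z,z')-H_\omega(y,z')-H_\omega(z,y')+H_\omega(y,y'),
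\]
where $y,y'$ are two more uniform seeds. This costs $o(U_H)$ by Lemma \ref{lem:rules}(d). In the duality step, $g$ is then replaced by a function of norm at most $4$ that is centered in each of $z$ and $z'$.

Independent centered variables satisfy $\E|\sum X_i|^q\le2\sum\E|X_i|^q$ \cite{vBE}. Condition on everything except the ends of the spare legs. Apply this inequality to the left ends, and then to the right ends. We get $\E|\Xi|^q\le C\,\E\sum|W|^q$, with $C$ depending only on $q$ and $\gamma$.
\end{proof}

\subsection{Closing the system}

\begin{proof}[Proof of (ii) in Theorem \ref{thm:main}]
Write $\nu\{\Delta^j\}$ for the state $\nu$ with $j$ further double legs in the state $\Delta$ at its two roots. Put $\cL\nu:=\mu\,\cA'\{\nu\}$. Expanding the Poisson law of the number of double legs gives
\[
\cR(\cA+\Delta)=\sum_{j\ge0}\frac{\mu^j}{j!}\cR(\cA)\{\Delta^j\}.
\]
So Lemma \ref{lem:rules}(b) and \eqref{eq:RA} yield
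\[
\Delta\approx\cL\Delta+(\cA'-\cA)+\sum_{j\ge2}\frac{\mu^j}{j!}\cA'\{\Delta^j\}.
\]
Iterating a fixed number $\ell$ of times, we get
\begin{equation}\label{eq:iterate}
\Delta\approx\cL^\ell\Delta+\sum_{i<\ell}\cL^i(\cA'-\cA)+\sum_{i<\ell}\sum_{j\ge2}\frac{\mu^j}{j!}\cL^i\big(\cA'\{\Delta^j\}\big).
\end{equation}

Every term has the form $\cL^i\big((w\cQ_{d+1})\{\Delta^j\}\big)$, where $w$ is $\tilde L_{d+1}-\tilde L_d$ or a multiple of $\tilde L_{d+1}$. Such a state consists of a pair of paths of length $i$ with trees hanging from them. Extend these trees to the total depth $h=i+d+1$ by rule (c). By the Mecke formula, the result is $\nu_{W,j}$, where $W$ is supported on pairs at depth $i$ and
\[
W(v,v')=\tilde\lambda^{-i}\,w(t_v,t'_{v'})\prod_{a=0}^{i-1}\tilde L_{d+1}(t^a,t'^a).
\]
Here $t^a$ and $t'^a$ are the trees that hang off the paths to $v$ and $v'$ at depth $a$. The Mecke formula also gives, for $q'\in\{q,q_+\}$,
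\begin{equation}\label{eq:W}
\E\sum_{v,v'}|W|^{q'}=\big(\mu\tilde\lambda^{1-q'}\|\tilde L_{d+1}\|_{q'}^{q'}\big)^i\,\|w\|_{q'}^{q'}\le\tilde m(q')^i\,\|w\|_{q'}^{q'} .
\end{equation}
The number of pairs at depth $i$ has moments of all orders. So \eqref{eq:W} with $q'=q_+$ and H\"older's inequality give $\|\sum|W|\|_q\le C_\ell\|w\|_{q_+}$ for $i<\ell$. The constant $C_\ell$ does not depend on $d$ or $\eps$.

Apply \eqref{eq:sharp2} to the first term of \eqref{eq:iterate}, and \eqref{eq:sharp1} to the others. The tail of the sum over $j$ is controlled by \eqref{eq:crude}. We find
\[
\frac{|[\Delta]_H|}{U_H}\le C_0\mu\|\tilde L\|_q\,\tilde m(q)^{(\ell-1)/q}\,\eps
+C_\ell\sum_{j\ge2}(C_0\mu\eps)^j
+C_\ell\|\tilde L_{d+1}-\tilde L_d\|_{q_+}+o(1).
\]
Since $\tilde m(q)<1$, we can choose $\ell$ so that the first term is at most $\eps/8$. Next choose $\eps$ so that the second is at most $\eps/8$. Finally, by Lemma \ref{lem:thin}, choose $d$ so that the third is at most $\eps/8$.

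For large $n$ we conclude that $|[\Delta]_H|\le\eps U_H/2$. In other words, the ratio in \eqref{eq:M} is at most $\cM/2$ whenever $k\ge1$ and $|Z|\le K$. It is at most $1$ in all other cases. As $\cM$ is finite, $\cM\le1$.

For the averaged estimator $F\in\cF(1,\emptyset)$, the bound \eqref{eq:crude} now reads $\mathrm{ov}(F)=[\Theta]_F\le C\|F\|_r$.
\end{proof}

\section{An algorithm for the hard phase}\label{sec:algo}

\begin{theorem}\label{thm:algo}
Let $\mu>1$, let tree testing be infeasible, and let $x\in(\delta,1)$. There are $\beta>0$ and an algorithm with running time $\exp(O(n^x\log^2n))$ that, with high probability, matches at least $\beta n$ nodes and makes no error.

If $\sigma_*$ is revealed on a set of $\lceil n^x\rceil$ nodes chosen independently of the graphs, polynomial time suffices.
\end{theorem}

Put $p:=1-x$, so that $m(1+p)>1$. By martingale convergence, we can choose a depth $d\ge1$ and a partition of the trees of depth at most $d$ into finitely many \emph{types}, such that the likelihood ratio $\sL>0$ of the pair of types satisfies $\mu\lambda^{-p}\Ecorr[\sL^p]>1$. Set
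\[
\Lambda(z):=\log\Ecorr[\sL^z],\quad a:=\Lambda'(p),\quad I:=pa-\Lambda(p),\quad h:=\log\mu-I,\quad b:=\log\lambda-a .
\]
The convex function $\log\mu-z\log\lambda+\Lambda(z)$ is positive at $p$ and nonpositive at $q_*-1>p$. Hence $b>0$ and $h>pb$. Taking $c$ slightly above $p/h$, and then $\eps>0$ small, we have
\begin{equation}\label{eq:c}
p<c(h-\eps)<2p,\qquad c(h+b+2\eps)<1+p .
\end{equation}
Constants $B$, $A$ and $k$ will be fixed in this order. Let $\ell:=2B\lfloor c\log n/(2B)\rfloor+3$.

\begin{definition}
For a path $(v_0,\dots,v_\ell)$ and $0<i<\ell$, the \emph{side tree} at $v_i$ is the tree of non-backtracking walks of length at most $d$ from $v_i$ whose first step is not along the path.

A \emph{link} is a pair of paths of length $\ell$, one in $G$ and one in $G'$, whose side trees satisfy
\begin{equation}\label{eq:link}
\sum_{i\in J}\log\sL(t_i,t'_i)\ge(a-\eps)|J|-A\qquad\text{for every interval }J\subseteq\{1,\dots,\ell-1\}.
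\end{equation}

A \emph{web} on $U\subseteq V(G)$ is a simple graph of maximum degree at most $k$. Its nodes, called \emph{hubs}, are pairs $(u,u')\in U\times V(G')$ that form a partial matching. Its edges are links joining the hubs. In each of $G$ and $G'$, the paths have disjoint interiors that avoid the hubs. A hub is \emph{false} if $u'\ne\sigma_*(u)$.
\end{definition}

\begin{lemma}[true webs exist]\label{lem:complete}
For suitable $B$ and $A$, and every $k$, there is $\beta>0$ such that the following holds. If $U_1,U_2$ are fixed disjoint sets of size $\lceil n^x\rceil$, then with high probability there is a $k$-regular web that is bipartite between $U_1$ and $U_2$, has no false hub, and has at least $\beta n^x$ hubs on each side.
\end{lemma}

\begin{lemma}[false hubs do not occur]\label{lem:sound}
Let $k$ be large, and let $U$ be a fixed set of size at most $3n^x$. With probability $1-O(n^{-2})$, no web on $U$ has a nonempty set of false hubs all of which have degree $k$.
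\end{lemma}

Both proofs are in Appendix \ref{app}.

\begin{proof}[Proof of Theorem \ref{thm:algo}]
Split $V(G)$ into blocks of size $2\lceil n^x\rceil$, discarding the remainder. For each block, enumerate all $k$-regular webs on it and output their hubs. A web is described by $O(n^x\log n)$ nodes, which gives the running time.

By Lemma \ref{lem:sound} and a union bound, no output is false. By Lemma \ref{lem:complete} and Markov's inequality, with high probability at least half of the blocks contribute at least $\beta n^x$ hubs.

If $\sigma_*$ is known on a set $U_0$, output each pair $(i,j)$ that is the center of a star-shaped web whose $k$ leaves are known pairs. With high probability there are only polynomially many paths of length at most $\ell$, so this takes polynomial time. Apply Lemma \ref{lem:sound} to the sets $U_0\cup\{i\}$. Apply Lemma \ref{lem:complete} to $U_0$ and each block in a partition of its complement into sets of size $\lceil n^x\rceil$.
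\end{proof}

\section{Conclusion}\label{sec:end}

The fractional moments \eqref{eq:m} decide whether tree testing is feasible. Off the critical surface, they also decide whether polynomials of subpolynomial degree can align sparse graphs in every $\ell^r$ loss.

For $ss'<\alpha$ and $\lambda ss'>1$, this gives a two-sided answer to the question of \cite{MM} on non-local algorithms. One such algorithm succeeds in time $\exp(n^{\delta+o(1)})$. By \eqref{eq:deltabounds}, $\delta$ is of order $1/\log\lambda$ for large $\lambda$, and tends to $1$ as $\lambda$ decreases to $1/(ss')$. On the other hand, no estimator of degree $n^{o(1)}$ succeeds in any $\ell^r$ loss with $r>2$.

\paragraph{Open questions.}
\begin{itemize}
\item Does the bound $\mathrm{loss}_r\ge1-o(1)$ extend to $r=2$? Above Otter's threshold, $(L_d)$ is unbounded in $L^2$, so a different inequality is needed.
\item Does the lower bound hold up to degree $n^{\delta-o(1)}$ when $\delta>1/2$?
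\item What happens on the critical surface, in the subgraph case $s'=1$, and with different node numbers?
\end{itemize}

\appendix
\section{Appendix: Deferred proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:influence}}
We combine a noise semigroup with Markov's inequality for polynomials, as is done for bounded functions in \cite{FHKL}.

Let $E_v$ average over the states of all pairs at $v$, and put $\mathcal N:=\sum_v(1-E_v)$. The operator $e^{-t\mathcal N}=\prod_v\big(e^{-t}+(1-e^{-t})E_v\big)$ is a contraction of $L^r$. Moreover, $e^{-t\mathcal N}H$ is a polynomial in $e^{-t}$ of degree at most $2D$. Markov's inequality on $[0,1]$ gives $\|\mathcal NH\|_{(N)}\le8D^2\|H\|_{(N)}$.

Let $H^v$ be the value of $H$ after resampling the pairs at $v$. For real $y,z$ we have $(y-z)(|y|^{r-2}y-|z|^{r-2}z)\ge2^{2-r}|y-z|^r$. Therefore
\[
\sum_v\E|H-H^v|^r\le C\,\E\big[|H|^{r-2}H\,\mathcal NH\big]\le CD^2\|H\|_{(N)}^r .
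\]
The nodes outside $Z$ are exchangeable, so each of their terms is $O(D^2/n)\|H\|_{(N)}^r$. Resample the nodes of $S$ one after another. They all become isolated with probability bounded below, independently of the original frame. This proves the first claim.

For the second, let $v=N+1$. By exchangeability, the event that $v$ carries a mark contributes $O(D/n)\|H\|_{(N+1)}^r$ to $\|H\|^r_{(N+1)}$. Conditionally on its complement, $H^{-v}$ is distributed as $H$ on $[N]$. Thus $\|H\|_{(N+1)}\le\|H\|_{(N)}+o(\|H\|_{(N+1)})$. \qed

\subsection{Proof of Lemma \ref{lem:cost}}
Since $H$ is affine in each multiplicity, parallel edges can be reduced to zero or one edge, at a total cost $C^{|\pi|}$. The same is true of legs that share both ends, once we condition on which legs do so. These reductions increase neither $\chi$ nor $\kappa$. So assume that $\pi$ is simple and that the legs at each node have distinct ends.

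Let $\pi$ have $v_0$ nodes, $e$ edges, $g$ legs, $a$ marks and $u$ unmarked components. Consider the random frame on $[N]$ with $N=n+v_0$. A \emph{candidate} is an injection of all new nodes into $[N]\setminus Z$, together with an end outside its image for each leg. It is a \emph{copy} if the following hold:
\begin{itemize}
\item each image node has exactly the prescribed edges in its own graph, and is isolated in the other graph;
\item the occupied marks are at their prescribed places, and all other marks avoid the image.
\end{itemize}
A candidate is a copy with probability at least $C^{-|\pi|}n^{-e-g-a}$. This is where we use $s,s'<1$. Given this event, the other $n$ nodes carry a random frame, and $H$ takes the value $H\circ\pi$. Summing over candidates gives
\[
\E\big[|H|^r\,\#\text{copies}\big]\ge C^{-|\pi|}n^{v_0-e-a}\|H\circ\pi\|^r .
\]
A frame contains at most $\kappa(\pi)^rN^u$ copies. Indeed, a copy is determined by the image of one node in each unmarked component and by an ordering of the neighbors of each image node. Finally, $\|H\|_{(N)}\le2^{v_0}\|H\|$ by Lemma \ref{lem:influence}. This proves (a).

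For (b), count the copies of all the $\pi_J$ together. The same upper bound holds, because a candidate is a copy for at most one $J$.

For (c), remove the nodes of the unmarked component one at a time. For each removal, repeat the count with $|H-H^{-\{w\}}|^r$ in place of $|H|^r$, where $w$ is the image of the removed node. There are $O(N^{u-1})$ copies for each $w$, and Lemma \ref{lem:influence} applies. \qed

\subsection{Exploring neighborhoods}
The last two proofs use the usual coupling with a branching process. Suppose that the states of some pairs have been revealed. Suppose also that a set of at most $n^{1-\eta}$ \emph{discovered} nodes, with $\eta>0$ fixed, contains both ends of each revealed edge and at least one end of each revealed pair. Let $v$ be a discovered node with no revealed pair leading to an undiscovered node.

To \emph{explore} from $v$ to a fixed depth, run a breadth-first search that queries unrevealed pairs one at a time. Abort at the first edge that leads to a discovered node, or when $\log n$ nodes have been found.

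Each node has at least $n-n^{1-\eta}-\log n$ fresh potential neighbors. Hence, uniformly in the past, the exploration can be coupled with an independent \emph{ideal tree} so that, with probability $1-o(1)$, it does not abort and equals that tree. In the ideal tree, each node has $\Poi(\mu)$ common, $\Poi(\lambda s-\mu)$ left-only and $\Poi(\lambda s'-\mu)$ right-only children. Its left and right root components have the law $\Pcorr$.

\subsection{Proof of Lemma \ref{lem:complete}}
In the ideal tree, call a node at depth $B$ \emph{good} if its path from the root is common and
\[
\sum_{i=1}^{B-d}\log\sL(t_i,t'_i)\ge(a-\eps/2)(B-d).
\]
This is determined by the first $B$ generations. By the Mecke formula and Cram\'er's theorem, the expected number of good nodes is at least $\mu^Be^{-IB-o(B)}=e^{hB-o(B)}$.

Fix $B$ so that this number exceeds $4e^{(h-\eps)B}$. Take it also so large that the displayed inequality forces the positions $0,\dots,B-1$ to have total score at least $(a-\eps)B$, whatever the other $d$ side trees are. Then there is a fixed bounded law with mean $e^{(h-\eps)B}>1$ such that, for large $n$, from each exploration to depth $B$ we can retain a number of good nodes with exactly this law.

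Declare $U_1\cup U_2$ discovered. From each of its nodes, explore to depth $1$ and look for $k$ common neighbors. From each of these neighbors, run $N:=(\ell-3)/(2B)$ generations of the branching process of retained good nodes. We call each such process a \emph{branch}.

The expected number of discovered nodes is at most $n^{x+c(h-\eps)/2+o(1)}$. By \eqref{eq:c}, the number stays below $n^{1-\eta}$ with high probability, for some $\eta>0$. By the Paley--Zygmund inequality, the last generation of a branch has at least $\frac12e^{(h-\eps)NB}$ nodes with probability bounded below. So, with high probability, a positive fraction of each $U_i$ has $k$ branches of this size. On each side, form $k$ groups of such nodes, all of the same size $\Theta(n^x)$, indexed by $\mathbb Z/k\mathbb Z$. Index the branches of each node in the same way.

No pair between two nodes of last generations has been queried. Two given branches are therefore joined by a common edge between their last generations, independently for different pairs of branches, with probability at least
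\[
C^{-1}\min\big(1,n^{c(h-\eps)-1}\big)\ge n^{-x+\eta'},
\]
where $\eta'>0$ by \eqref{eq:c}. This is far above the threshold for a perfect matching in a random bipartite graph. So for all $i,j$ we can match the $j$-th branches of group $i$ in $U_1$ with the $j$-th branches of group $i+j$ in $U_2$.

We obtain a simple $k$-regular bipartite graph whose edges are internally disjoint common paths of length $\ell$. The interior of each path consists of $2N$ blocks of score at least $(a-\eps)B$, and two more nodes. Since $\log\sL$ is bounded, \eqref{eq:link} holds for a constant $A=O(B)$. \qed

\subsection{Proof of Lemma \ref{lem:sound}}
Let $k=6k_0+1$, and consider such a web with $f\ge1$ false hubs. Recall that $\sigma_*=\mathrm{id}$, so left and right paths may overlap.

\emph{Selecting links.} Each hub lies on at most one link whose two paths are reverses of each other. Excluding these leaves at least $3k_0f$ links with a false end. In none of them do the two paths have the same edge set.

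If the right path of one of these links is covered by their left paths, draw an arrow to another link whose left path contains one of its edges. A directed graph with out-degrees at most $1$ is $3$-colorable, and left paths are edge-disjoint. So we can select $M:=k_0f$ links such that no selected right path is contained in the union $\cP$ of the selected left paths.

There are at most $n^{2f}\binom{2f|U|}{M}\le n^{2f}(Cn^x)^M$ choices for the false hubs and the ends of the selected links. Fix one. We bound the expected number of systems of links with these ends.

\emph{Counting paths.} The expected number of systems of left paths is at most $((\lambda s)^\ell/n)^M$. Fix the left paths, and note that $|\cP|\le n^{x+o(1)}$.

A right path alternates between $j+1$ \emph{runs} in $\cP$, which may be single nodes, and $j\ge1$ \emph{detours} that meet $\cP$ only at their ends. There are at most $|\cP|^{j-1}(C\ell^2)^{j+1}$ choices for the runs and for the lengths of the detours. A detour of length $i$ contributes at most $(\lambda s')^i/n$ to the expected count, and an edge in a run contributes $s'$. Let $J$ be the total number of runs, and $e$ the total number of edges in runs.

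\emph{The cost of \eqref{eq:link}.} Condition on the presence of all these paths. A \emph{position} is an interior index on a selected link. It has a left node $v$ and a right node $v'$. Call it \emph{free} if $v'$ is not interior to a left path, \emph{aligned} if $v'=v$, and \emph{shifted} otherwise.

Let $n_0,n_1,n_2$ be the numbers of positions of these three kinds. Each kind forms $O(J)$ intervals, and $n_1+n_2\le e+O(J)$. Let $\Pi$ be the product of $\sL(t_i,t'_i)^\theta$ over all positions, where $\theta$ equals $1+p$, $p$ and $(1+p)/2$ for the three kinds.

Suppose first that the side trees at distinct nodes come from independent ideal trees. Join two positions if the left node of one is the right node of the other. The components are of three kinds.
\begin{itemize}
\item An aligned position contributes $\Ecorr[\sL^p]=e^{\Lambda(p)}$ to $\E\Pi$.
\item A chain starts at a free position and continues through shifted ones. Integrate from its far end, using $\Eind[\sL^\theta\mid t']\le1$ for $\theta\in[0,1]$. It contributes at most $\Eind[\sL^{1+p}]=e^{\Lambda(p)}$.
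\item In a cycle of shifted positions, each ideal tree appears in exactly two factors. By the generalized H\"older inequality \cite{Fin}, it contributes at most $e^{\Lambda(p)/2}$ per position.
\end{itemize}
Since $\Lambda(p)\ge0$, we get $\E\Pi\le e^{\Lambda(p)(n_0+n_1+n_2/2)}$ in this ideal situation.

For the actual side trees, declare all nodes on the paths discovered. All but $O(J)$ of the interior nodes have degree $2$ in the union of the paths. Explore from each of these in turn, to depth $d$. An exploration that aborts or differs from its ideal tree spoils at most two nodes, namely its root and the node that it hits.

There are finitely many types, so the conditional probability of each such failure remains $o(1)$ given the past and all ideal types. Each spoiled or exceptional node changes $\Pi$ by a bounded factor. The bound on $\E\Pi$ therefore holds up to a factor $C^Je^{o(M\ell)}$.

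By Markov's inequality, all selected pairs of paths satisfy \eqref{eq:link} with probability at most
\[
C^Je^{(2\eps+o(1))M\ell}\,e^{-(I+a)n_0-In_1-(I+a)n_2/2}\le C^J\lambda^{e}\,e^{-(I+a-2\eps-o(1))M\ell}.
\]
Here we used $a<\log\lambda$ and $I<\log\mu<\log\lambda$.

\emph{Conclusion.} The factor $\lambda^e$ turns the weight $s'$ of each edge in a run into $\lambda s'$. For each right path,
\[
\sum_{j\ge1}n^{-j}|\cP|^{j-1}(C\ell^2)^{j+1}\le n^{-1+o(1)}.
\]
Since $\lambda^2ss'e^{-I-a}=e^{h+b}$, the probability that such a web exists is at most
\[
\sum_{f\ge1}n^{2f}\big(n^{x-2+c(h+b+2\eps)+o(1)}\big)^{k_0f}.
\]
The inner exponent is negative by \eqref{eq:c}, so the sum is $O(n^{-2})$ for large $k_0$. \qed

\end{document}
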